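\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb}

\title[]{The Newlander--Nirenberg theorem on pseudoconvex Lipschitz domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\cc}{{\bf C}}
\newcommand{\rr}{{\bf R}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\ov}{\overline}
\newcommand{\pd}{\partial}
\newcommand{\db}{\overline\partial}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\IM}{\operatorname{Im}}
\newcommand{\mh}[1]{\medskip\noindent{\bf #1.}}

\begin{document}

\begin{abstract}
Let $J$ be a smooth almost complex structure which is integrable on one side of a Lipschitz hypersurface. If that side is pseudoconvex, we construct holomorphic coordinates on it that are smooth up to the boundary. This removes the smoothness of the boundary from a theorem of Catlin. The result is false for continuous boundaries.

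The method also gives Hamilton's stability theorem for complex structures on strictly pseudoconvex compact sets, with no regularity of the boundary. In the opposite direction, we show that Hamilton's theorem fails on every smoothly bounded pseudoconvex domain in $\cc^n$, $n\geq2$, which is not strictly pseudoconvex.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec1}

Our main result is a Newlander--Nirenberg theorem up to a nonsmooth boundary.

\begin{thm}\label{thm1}
Let $J$ be a $\cC^\infty$ almost complex structure near $p\in\rr^{2n}$. Let $\Omega$ be an open set with Lipschitz boundary and $p\in\pd\Omega$. Assume that $J$ is integrable on $\Omega$ and that $\Omega$ is $J$-pseudoconvex at $p$. Then there is a $\cC^\infty$ diffeomorphism from a neighborhood of $p$ onto an open set in $\cc^n$ which is $J$-holomorphic on $\Omega$.

For $n\geq3$ this is false if $\pd\Omega$ is only the graph of a continuous function.
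\end{thm}

Integrability means that the Nijenhuis tensor $\cN_J$ vanishes, so that $(\Omega,J)$ is a complex manifold. Nothing is assumed about $\cN_J$ on the other side. We call $\Omega$ {\it $J$-pseudoconvex at $p$} if, for some neighborhood $O$ of $p$, the manifold $(\Omega\cap O,J)$ has a continuous plurisubharmonic exhaustion function. This holds for a $\cC^2$ boundary with nonnegative Levi form, and at corners formed by such boundaries; see Remark~\ref{levi}. A structure given smoothly on $\ov\Omega$ alone is also covered, since it extends by Stein's theorem~\cite{St}.

\medskip

The problem has a global version, due to Hamilton~\cite{Ha}. Let $J_0$ be the standard structure. Call a bounded domain $D\subset\cc^n$ {\it stable} if every smooth integrable structure on $\ov D$ that is sufficiently $\cC^\infty$-close to $J_0$ is induced by a smooth embedding of $\ov D$ in $\cc^n$. Hamilton proved that smooth strictly pseudoconvex domains are stable.

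We will say that a compact set $K$ is {\it strictly pseudoconvex} if
$$
K=\{z\in O\colon \rho(z)\leq0\ \text{for all }\rho\in\mathcal R\},
$$
where $O$ is open and $\mathcal R\subset\cC^2(O)$ is a family which satisfies, for one constant $\Lambda$,
\begin{equation}\label{spc}
|\nabla\rho|+|\nabla^2\rho|\leq\Lambda,\qquad \sum\rho_{\alpha\ov\beta}\,v^\alpha\ov{v^\beta}\geq|v|^2 .
\end{equation}
Any finite intersection of closed $\cC^2$ strictly pseudoconvex domains is an example, with no transversality required. So is any intersection of closed balls of a fixed radius. A tensor is {\it flat} on a set if it vanishes there with all its derivatives.

\begin{thm}\label{thm2}
There is an integer $k=k(n)$ with the following property. Let $K\subset\cc^n$ be compact and let $\gamma>0$. Let $J$ be a $\cC^\infty$ almost complex structure on $\cc^n$ with $\cN_J$ flat on $K$. Assume that either
\begin{itemize}
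\item[$a)$] $K$ is strictly pseudoconvex, or
\item[$b)$] $K$ is the closure of a convex domain which has a continuous $J$-plurisubharmonic exhaustion function.
\end{itemize}
If $\|J-J_0\|_{\cC^k}<\epsilon(K,\gamma)$, there is a $\cC^\infty$ diffeomorphism $F$ from a neighborhood of $K$ onto an open set in $\cc^n$ such that $F_*J-J_0$ is flat on $F(K)$. On $K$, the derivatives of $F-\id$ of order at most two are bounded by $\gamma$.
\end{thm}

\begin{thm}\label{thm3}
Let $n\geq2$, and let $D\subset\cc^n$ be a bounded pseudoconvex domain with $\cC^\infty$ boundary which is not strictly pseudoconvex. There are complex structures $J_\nu$, defined near $\ov D$ and tending to $J_0$ in $\cC^\infty(\ov D)$, such that $df_1\wedge\dots\wedge df_n\equiv0$ for all $J_\nu$-holomorphic functions $f_1,\dots,f_n$ on $D$.
\end{thm}

Thus a smoothly bounded pseudoconvex domain in $\cc^n$, $n\geq2$, is stable if and only if it is strictly pseudoconvex.

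\medskip

Let us describe the method. It comes from the treatment of the CR vector bundle problem by Gong and Webster~\cite{GW}. They estimate a homotopy formula only on shrinking domains, with constants that blow up like a fixed power of the amount of shrinking. A rapid iteration absorbs these constants without Nash--Moser smoothing, and a dilation provides the initial smallness. The scheme goes back to Webster's proof~\cite{We} of the interior Newlander--Nirenberg theorem.

In those papers the domains shrink to an open set and the result is an interior one. We let them shrink {\it from the outside} onto $\ov\Omega$. Interior estimates then give regularity up to $\pd\Omega$, and no boundary estimate is needed. Write $U_\sigma$ for the set of points at distance more than $\sigma$ from the complement of $U$. The two ingredients are the following.
\begin{itemize}
\item[(i)] On any bounded pseudoconvex open set $U$, a change of coordinates replaces a structure at distance $\epsilon$ from $J_0$ by one at distance $\sigma^{-s}(\epsilon^2+\|\cN_J\|)$ on $U_\sigma$.
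\item[(ii)] If an open set $G$ is pseudoconvex for a structure within $\eta^8$ of $J_0$ in $\cC^1$, there is a $J_0$-pseudoconvex open set $V$ with $G_{C\eta}\subset V\subset G$.
\end{itemize}
The precise statements are Lemma~\ref{step} and Proposition~\ref{stab}.

Our domains contain points where $J$ is not integrable. However, on a $\delta$-neighborhood of $\ov\Omega$ the tensor $\cN_J$ is smaller than every power of $\delta$, and this outweighs the constant in (i). The main difficulty is to find pseudoconvex neighborhoods. For $J_0$ one would translate the Lipschitz domain. For $J$ there are no translations until the coordinates have been found. We therefore construct the coordinates and the neighborhoods alternately. In approximate coordinates, (ii) gives a pseudoconvex set which can be translated. On the translate, (i) gives much better coordinates, which in turn allow a much thinner neighborhood.

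\medskip

We now turn to earlier results. The local problem is discussed by Hill~\cite{Hi1}, who showed that boundary coordinates need not exist in general~\cite{Hi2}. For $\cC^\infty$ boundaries it was solved by Catlin~\cite{Ca} in the pseudoconvex case, and by Hanges--Jacobowitz~\cite{HJ} in the strictly pseudoconvex case. Gan--Gong~\cite{GG} obtained the local theorem and Hamilton's theorem for strictly pseudoconvex $\cC^2$ boundaries. For structures of finite smoothness, see also Shi~\cite{Sh} and Gong--Shi~\cite{GS}; the latter allow boundaries with three negative Levi eigenvalues as well. These works use estimates for $\db$ up to the boundary. To our knowledge, Theorem~\ref{thm1} was open even for weakly pseudoconvex $\cC^2$ boundaries, and for the corner formed by two strictly pseudoconvex hypersurfaces.

For the linear $\db$-equation, the use of thin pseudoconvex neighborhoods and flat errors is due to H\"ormander--Wermer~\cite{HW} and Dufresnoy~\cite{Du}. Our proof of (ii) follows the classical proof of Oka's theorem on the boundary distance, with the discs of Nijenhuis--Woolf~\cite{NW}. The regluing in Theorem~\ref{thm3} is in the spirit of Rossi's example~\cite{Ro}. The continuous boundary in Appendix~\ref{appA} is modeled on a domain of Sibony~\cite{Si}.

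We consider only $\cC^\infty$ structures, and we do not recover the gain of derivatives obtained in \cite{Sh}, \cite{GS}. Boundaries of H\"older class are left open.

\section{Notation and change of coordinates}\label{sec2}

Let $B_r=\{z\in\cc^n\colon|z|<r\}$. For a set $E$ and an open set $U$, put
$$
E^\delta=\{z\colon\dist(z,E)<\delta\},\qquad U_\sigma=\{z\colon\dist(z,\cc^n\setminus U)>\sigma\}.
$$
Unless a structure is named, ``pseudoconvex'' refers to $J_0$. Open sets need not be connected. If $U$ is bounded and pseudoconvex, so is $U_\sigma$. Also $U_{\sigma+\sigma'}\subset(U_\sigma)_{\sigma'}$.

Cutoff functions are obtained by mollifying characteristic functions. Thus a cutoff between two sets at distance $\delta$ has derivatives of order $l$ bounded by $C_l\delta^{-l}$. A quantity is $O(\delta^\infty)$ if it is $O(\delta^M)$ for every $M$. Constants $C$ depend only on $n$, unless we say otherwise.

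For $l=0,1,2$ define
$$
\|u\|_{U,l+\frac12}=\sum_{|I|\leq l}\Bigl(\sup_U|\pd^Iu|+\sup_{x\neq y\in U}\frac{|\pd^Iu(x)-\pd^Iu(y)|}{|x-y|^{1/2}}\Bigr).
$$
We omit $U$ when $U=\cc^n$. The H\"older ratios of the lower derivatives are included so that the next inequalities hold on arbitrary open sets.

A smooth map $F\colon\cc^n\to\cc^n$ is {\it admissible} if $\|F-\id\|_{5/2}\leq1/2$. It is then a diffeomorphism, both $F$ and $F^{-1}$ are $2$-Lipschitz, and $\|F^{-1}-\id\|_{5/2}\leq C\|F-\id\|_{5/2}$. For $a=\frac12,\frac32,\frac52$, the product and chain rules give
\begin{equation}\label{hold}
\|uv\|_{U,a}\leq C\|u\|_{U,a}\|v\|_{U,a},\qquad \|u\circ F^{\pm1}\|_{U,a}\leq C\|u\|_{F^{\pm1}(U),a}.
\end{equation}

\mh{The matrix of a structure}
We say that $J$ has matrix $A=(A_{\ov\alpha}^\beta)$ if its $(0,1)$ vectors are spanned by
$$
X_{\ov\alpha}=\pd_{\ov\alpha}+\sum_\beta A_{\ov\alpha}^\beta\pd_\beta,\qquad1\leq\alpha\leq n.
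$$
Structures near $J_0$ correspond smoothly and bijectively to small matrices. We also regard $A$ as an $n$-tuple of $(0,1)$-forms. The matrix $\hat A$ of $F_*J$ is determined by
\begin{equation}\label{xf}
XF=(X\ov F)(\hat A\circ F),\qquad XF=(X_{\ov\alpha}F^\beta).
\end{equation}
For $F=\id+f$ this reads
\begin{equation}\label{newA}
\hat A\circ F=(I+\db\,\ov f+A\,\pd\ov f)^{-1}(A+\db f+A\,\pd f).
\end{equation}

\mh{The Nijenhuis tensor}
Let $\cN_J(X,Y)=[JX,JY]-J[JX,Y]-J[X,JY]-[X,Y]$. The forms $\theta^\beta=dz^\beta-\sum A^\beta_{\ov\alpha}\,d\ov{z^\alpha}$ have type $(1,0)$ for $J$, and
$$
X_{\ov\alpha}A^\beta_{\ov\gamma}-X_{\ov\gamma}A^\beta_{\ov\alpha}
=\theta^\beta([X_{\ov\alpha},X_{\ov\gamma}])=-\tfrac14\theta^\beta\bigl(\cN_J(X_{\ov\alpha},X_{\ov\gamma})\bigr).
$$
Hence, if $\|A\|_{U,3/2}\leq1$,
\begin{equation}\label{dbA}
\|\db A\|_{U,1/2}\leq C\bigl(\|A\|_{U,3/2}^2+\|\cN_J\|_{U,1/2}\bigr).
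\end{equation}
Since $\cN_{F_*J}=F_*\cN_J$, for admissible $F$ we have
\begin{equation}\label{tens}
\|\cN_{F_*J}\|_{F(U),1/2}\leq C\|\cN_J\|_{U,1/2}.
\end{equation}

Suppose that $Z$ is closed, that $J$ is smooth on $\ov{B_3}$, and that $\cN_J$ is flat on $Z\cap B_3$. Then for $\delta\leq1/6$ and every $l\geq1$,
\begin{equation}\label{flat}
\|\cN_J\|_{Z^\delta\cap B_2,1/2}\leq C_l\,\|\cN_J\|_{\cC^l(B_3)}\,\delta^{l-1}.
\end{equation}
Indeed, on $Z^{2\delta}\cap B_{5/2}$ Taylor's theorem bounds $|\cN_J|+\delta|\nabla\cN_J|$ by $C_l\|\cN_J\|_{\cC^l(B_3)}\delta^l$. In the H\"older ratio we use the gradient when $|x-y|<\delta$, and the supremum otherwise.

\section{A homotopy formula on shrinking domains}\label{sec3}

We have no control of the boundaries of our domains, so we use $L^2$ solutions in place of integral kernels. Two standard facts are needed.

The first is H\"ormander's theorem \cite[Theorem 2.2.3]{Ho}. If $U\subset B_3$ is pseudoconvex and $g$ is a $\db$-closed $(0,q)$-form in $L^2(U)$, $q\geq1$, then $g=\db w$ with $\|w\|_{L^2}\leq C\|g\|_{L^2}$.

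The second is the interior Schauder estimate; see \cite[Chapters 4 and 8]{GT}. If $\Delta w=\operatorname{div}g$ on $B_1$, then
\begin{equation}\label{sch}
\|w\|_{B_{1/2},a+1}\leq C\bigl(\|g\|_{B_1,a}+\|w\|_{L^2(B_1)}\bigr),\qquad a=\tfrac12,\ \tfrac32.
\end{equation}

\begin{prop}\label{hf}
There is an $s_0=s_0(n)$ with the following property. Let $U\subset B_3$ be pseudoconvex, and let $\varphi$ be a smooth $(0,1)$-form with $\|\varphi\|_{U,3/2}<\infty$. Then
$$
\varphi=\db P\varphi+Q\db\varphi,
$$
where $P\varphi$ and $Q\db\varphi$ are smooth on $U$ and, for $0<\sigma<1$,
$$
\|P\varphi\|_{U_\sigma,5/2}\leq C\sigma^{-s_0}\|\varphi\|_{U,3/2},\qquad
\|Q\db\varphi\|_{U_\sigma,3/2}\leq C\sigma^{-s_0}\|\db\varphi\|_{U,1/2}.
$$
\end{prop}

\begin{proof}
Let $v=Q\db\varphi$ be the solution of $\db v=\db\varphi$ of least $L^2$ norm. Let $u=P\varphi$ be the solution of $\db u=\varphi-v$ of least $L^2$ norm. Then
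$$
\|v\|_{L^2}\leq C\|\db\varphi\|_{U,1/2},\qquad\|u\|_{L^2}\leq C\|\varphi\|_{U,3/2}.
$$
Let $\vartheta$ be the formal adjoint of $\db$. Since $v$ is orthogonal to $\ker\db$, we have $\vartheta v=0$. The operator $\Box_0=\vartheta\db+\db\vartheta$ is a constant multiple of $\Delta$, and
$$
\Box_0v=\vartheta\db\varphi,\qquad\Box_0u=\vartheta(\varphi-v).
$$
Thus $u$ and $v$ are smooth.

Rescale \eqref{sch} to balls of radius $\sigma/2$. First apply it to $v$, with centers in $U_{\sigma/2}$. Then apply it to $u$, with centers in $U_\sigma$. Each rescaling costs a fixed power of $\sigma$. H\"older ratios at points with $|x-y|\geq\sigma/4$ are bounded by $C\sigma^{-1/2}$ times the supremum. This gives both estimates.
\end{proof}

\section{One step of the iteration}\label{sec4}

\begin{lemma}\label{step}
There is an integer $s=s(n)\geq2$ with the following property. Let $U\subset B_3$ be pseudoconvex and $0<\sigma\leq1/2$. Let $J$ be a smooth structure on $U$ whose matrix satisfies $\|A\|_{U,3/2}\leq\sigma^{2s}$. Then there is an admissible map $\Phi=\id+f$, with $f$ compactly supported in $U$, such that
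\begin{gather}
\label{st1}\|f\|_{5/2}\leq\sigma^{-s}\|A\|_{U,3/2}\leq\sigma/2,\\
\label{st2}\|\hat A\|_{U_\sigma,3/2}\leq\sigma^{-s}\bigl(\|A\|_{U,3/2}^2+\|\cN_J\|_{U,1/2}\bigr),
\end{gather}
where $\hat A$ is the matrix of $\Phi_*J$.
\end{lemma}

\begin{proof}
Let $\chi$ be a cutoff which is $1$ on $U_{\sigma/2}$ and is supported in $U_{\sigma/3}$. Put $f=-\chi PA$. By Proposition~\ref{hf} on $U_{\sigma/4}$,
$$
\|f\|_{5/2}\leq C\sigma^{-s_0-3}\|A\|_{U,3/2}.
$$
Since $\sigma\leq1/2$, the constant $C$ is absorbed by taking $s$ large. This gives \eqref{st1}. In particular $\Phi$ is admissible, $\Phi(U)=U$, and $\Phi^{-1}(U_\sigma)\subset U_{\sigma/2}$.

On $U_{\sigma/2}$ we have $A+\db f=Q\db A$. By Proposition~\ref{hf} and \eqref{dbA},
$$
\|A+\db f+A\,\pd f\|_{U_{\sigma/2},3/2}\leq C\sigma^{-s_0-3}\bigl(\|A\|^2_{U,3/2}+\|\cN_J\|_{U,1/2}\bigr).
$$
As $\|f\|_{5/2}\leq2^{-s}$, a Neumann series shows that the inverse matrix in \eqref{newA} has norm at most $C$ when $s$ is large. Now \eqref{st2} follows from \eqref{newA} and \eqref{hold}, after enlarging $s$ once more.
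\end{proof}

\section{Rapid iteration. Smoothness of the limit}\label{sec5}

From now on $M_0=16s+4$, so that $M_0\geq36$. The next proposition reduces our existence theorems to the geometric condition $c)$.

\begin{prop}\label{kam}
For $0<c\leq1/2$ there is a $\delta_*=\delta_*(n,c)\in(0,1/6]$ with the following property. Let $0<\delta_0\leq\delta_*$, and let $J$ be a smooth structure on $B_4$ with matrix $A$. Let $K\subset\ov{B_1}$ be compact. For $0<\delta\leq\delta_0$, let $W(\delta)$ be open sets with $K^\delta\subset W(\delta)\subset B_2$. Assume the following.
\begin{itemize}
\item[$a)$] $\|A\|_{B_3,3/2}\leq\delta_0^{M_0}$.
\item[$b)$] $\|\cN_J\|_{W(\delta),1/2}$ is at most $\delta^{6M_0+1}$ for all $\delta\leq\delta_0$, and it is $O(\delta^\infty)$.
\item[$c)$] Let $\delta\leq\delta_0$ and let $F$ be smooth with $\|F-\id\|_{5/2}\leq c$. Suppose that $F_*J$ has a matrix $\hat A$ on $F(W(\delta))$ with $\|\hat A\|_{F(W(\delta)),3/2}\leq\delta^{M_0}$. Then there is a pseudoconvex open set $U$ such that
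\begin{equation}\label{nest}
U\subset F(W(\delta)),\qquad F(W(\delta^3))\subset U_{\delta^3}.
\end{equation}
\end{itemize}
Then there is a $\cC^\infty$ diffeomorphism $F$ from a neighborhood of $K$ onto an open set such that $XF$ is flat on $K$. On $K$, the derivatives of $F-\id$ of order at most two are bounded by $c$.
\end{prop}

By \eqref{xf}, the conclusion says that $F_*J-J_0$ is flat on $F(K)$.

\begin{proof}
Put $\delta_{j+1}=\delta_j^3$ and $W_j=W(\delta_j)$. We will construct smooth maps $F_j$, starting with $F_0=\id$, such that $\|F_j-\id\|_{5/2}\leq c$ and
\begin{equation}\label{ind}
\epsilon_j:=\|A_j\|_{F_j(W_j),3/2}\leq\delta_j^{M_0}.
\end{equation}
Here $A_j$ is the matrix of $(F_j)_*J$. For $j=0$ this is $a)$.

\mh{From one scale to the next}
Write $\delta=\delta_j$. Suppose that, for some $M\geq M_0$,
\begin{equation}\label{hypM}
\epsilon_j\leq\delta^M,\qquad\|\cN_J\|_{W_j,1/2}\leq\delta^{6M+1}.
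\end{equation}
By \eqref{ind} and $b)$, this is true for $M=M_0$. Take $U$ from $c)$ for the map $F_j$, and put $\sigma=\delta^4$. We apply Lemma~\ref{step} three times: on $U$, on $U_\sigma$, and on $U_{2\sigma}$. This gives maps $\Phi_i=\id+f_i$, and we set
$$
F_{j+1}=\Phi_3\circ\Phi_2\circ\Phi_1\circ F_j.
$$

Let us justify the three steps. Let $e_i$ be the norm $\|\cdot\|_{U_{i\sigma},3/2}$ of the matrix after $i$ steps, so that $e_0\leq\delta^M$. If $e_{i-1}\leq\delta^M$, then the lemma applies, because $M\geq8s$. It gives
\begin{equation}\label{fi}
\|f_i\|_{5/2}\leq\delta^{M-4s}\leq\delta .
\end{equation}
By \eqref{hold}, composing an admissible map with $\Phi_i$ changes it by at most $C\|f_i\|_{5/2}$. Hence every composition formed so far is within $3C\sum\delta_j\leq6C\delta_0$ of the identity. This is at most $c$ if $\delta_*$ is small.

Each $\Phi_i$ is the identity off $U$, and so it preserves $F_j(W_j)$. By \eqref{tens} and \eqref{hypM}, the Nijenhuis tensor at each step has norm at most $C\delta^{6M+1}\leq\delta^{6M}$ on $U$. Therefore
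$$
e_i\leq\delta^{-4s}(e_{i-1}^2+\delta^{6M}).
$$
Since $2\delta^{-4s}\leq\delta^{-M/4}$, we obtain in turn
$$
e_1\leq\delta^{7M/4},\qquad e_2\leq\delta^{3M},\qquad e_3\leq\delta^{5M}.
$$

Each $\Phi_i$ moves points by less than $\sigma$, and $6\sigma\leq\delta^3$. So \eqref{nest} gives $F_{j+1}(W_{j+1})\subset U_{3\sigma}$. We have shown that \eqref{hypM} implies
\begin{equation}\label{gain}
\epsilon_{j+1}\leq\delta_j^{5M}\leq\delta_{j+1}^{M+1},\qquad\|F_{j+1}-F_j\|_{5/2}\leq C\delta_j^{M-4s}.
\end{equation}
Taking $M=M_0$ completes the construction of the $F_j$.

The maps themselves do not depend on $M$. For each fixed $M$, the second inequality in \eqref{hypM} holds for all large $j$. Thus \eqref{gain} and induction on $M$ show that the first one also holds for all large $j$. Consequently $F_j$ converges in $\|\cdot\|_{5/2}$ to a map $F_\infty$ with $\|F_\infty-\id\|_{5/2}\leq c$. Using \eqref{xf}, we get
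\begin{equation}\label{rapid}
\|F_\infty-F_j\|_{5/2}=O(\delta_j^\infty),\qquad\sup_{W_j}|XF_j|=O(\delta_j^\infty).
\end{equation}

\mh{Smoothness}
So far no higher derivatives have been estimated. We obtain them from ellipticity in the original coordinates. In the rest of the proof constants may depend on $J$.

For $h\in H_0^1(B_3)$ we have $\|\db h\|_{L^2}=\|\pd h\|_{L^2}$. Since $A$ is small, $\|Xh\|_{L^2}$ is an equivalent Hilbert norm on $H^1_0(B_3)$. Hence there is a vector-valued $h_j\in H_0^1(B_3)$ such that, component by component,
$$
\int_{B_3}\langle Xh_j,X\psi\rangle=\int_{W_j}\langle XF_j,X\psi\rangle,\qquad\psi\in H_0^1(B_3).
$$
By \eqref{rapid}, $\|h_j\|_{H^1}=O(\delta_j^\infty)$. The map $\tilde F_j=F_j-h_j$ satisfies $\Box\tilde F_j=0$ on $W_j$, where $\Box=\sum X_{\ov\alpha}^*X_{\ov\alpha}$ is elliptic with smooth coefficients.

If $\Box g=0$ on $K^\delta$, then rescaled interior estimates give
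$$
\sup_{K^{\delta/2}}|\pd^Ig|\leq C_I\,\delta^{-n-|I|}\|g\|_{L^2(K^\delta)}.
$$
Apply this to $g=\tilde F_{j+1}-\tilde F_j$ and $\delta=\delta_{j+1}$. The $L^2$ norm of $g$ is $O(\delta_j^\infty)=O(\delta_{j+1}^\infty)$, and hence so is each derivative of $g$ on $K^{\delta/2}$. Let $\chi_j$ be a cutoff which is $1$ on $K^{\delta_j/4}$ and is supported in $K^{\delta_j/2}$. Then
$$
F=\chi_0\tilde F_0+\sum_{j\geq0}\chi_{j+1}(\tilde F_{j+1}-\tilde F_j)
$$
converges in $\cC^l(\cc^n)$ for every $l$. On $K^{\delta_j/4}$, the difference $F-\tilde F_j$ is a tail of this series, and it is $O(\delta_j^\infty)$ in $\cC^1$.

Let $x\in K$. By \eqref{rapid} and the bound on $h_j$, the $L^2$ norms of $XF$ and of $F-F_\infty$ on the ball $B(x,\delta_j/4)$ are $O(\delta_j^\infty)$. On the other hand, a $\cC^l$ function with a nonzero $l$-jet at $x$ has $L^2$ norm at least $c'r^{l+n}$ on $B(x,r)$, for some $c'>0$ and all small $r$. Therefore $XF$ is flat at $x$, and $F$ has the same $2$-jet at $x$ as $F_\infty$.

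Since $F_\infty$ is a diffeomorphism, $F$ is injective on $K$ and has invertible differential there. Thus it is a diffeomorphism on a neighborhood of $K$.
\end{proof}

\section{Stability of pseudoconvexity}\label{sec6}

In this section no regularity of the boundary is assumed.

\begin{prop}\label{stab}
There are positive constants $C_1,\eta_*$, depending only on $n$, with the following property. Let $0<\eta\leq\eta_*$, and let $J$ be a smooth structure on $\cc^n$ whose matrix satisfies $|A|+|\nabla A|\leq\eta^8$. Let $G\subset B_3$ be an open set on which $J$ is integrable and which has a continuous $J$-plurisubharmonic exhaustion function $\psi$. Then there is a pseudoconvex open set $V$ with
$$
G_{C_1\eta}\subset V\subset G.
$$
\end{prop}

\begin{proof}
Put $\epsilon=\eta^8$, $d=\dist(\cdot,\cc^n\setminus G)$ and $u=-\log d$. We first show that
\begin{equation}\label{mean}
u(a)\leq\frac1{2\pi}\int_0^{2\pi}u(a+e^{i\theta}b)\,d\theta+C\epsilon,\qquad a\in G,\quad|b|\leq d(a)/2.
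\end{equation}

Let $\mathbb D$ be the unit disc. Let $q$ be a holomorphic function on $\mathbb D$ whose real part has boundary values $\log d(a+e^{i\theta}b)$. These values are $1$-Lipschitz in $\theta$, so $|\RE(i\zeta q')|\leq1$. By the theorem of M.~Riesz on conjugate functions, $\|q'\|_{L^4(\mathbb D)}\leq C$. In particular $q$ is continuous on $\ov{\mathbb D}$. Also $|e^q|\leq2d(a)$. For a unit vector $v$ and $0\leq t\leq1$, put
$$
g_t(\zeta)=a+\zeta b+te^{q(\zeta)}v .
$$
Then $\|g_t'\|_{L^4}\leq Cd(a)$.

We deform these discs into $J$-holomorphic ones. The Cauchy--Green operator $T$ is a right inverse of $\pd_{\ov\zeta}$, and it is bounded from $L^4(\mathbb D)$ to $W^{1,4}(\mathbb D)\subset\cC^0(\ov{\mathbb D})$. Put $T_0\phi=T\phi-(T\phi)(0)$ and consider the equation
$$
h=g_t+T_0\bigl(\ov{h_\zeta}\,A(h)\bigr).
$$
On the ball $\|h-g_t\|_{W^{1,4}}\leq d(a)$, the last term has norm at most $C\epsilon d(a)$. Its Lipschitz constant in $h$ is at most $C\epsilon$, because $d(a)\leq3$. For small $\eta_*$, the contraction principle gives a solution $h_t$, continuous in $t$, with
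$$
h_t(0)=g_t(0),\qquad\sup|h_t-g_t|\leq C_2\epsilon d(a).
$$
It satisfies $h_{\ov\zeta}=\ov{h_\zeta}A(h)$, which says that $h_*\pd_{\ov\zeta}$ is a $(0,1)$ vector for $J$. By Weyl's lemma in holomorphic charts, $h_t$ is a holomorphic map into $(G,J)$ wherever its values lie in $G$.

Restrict $t$ to $[0,1-4C_2\epsilon]$. For $|\zeta|=1$ we have
$$
d(g_t(\zeta))\geq(1-t)\,d(a+\zeta b)\geq2C_2\epsilon d(a).
$$
So the curves $h_t(\pd\mathbb D)$ lie in one compact subset of $G$. Moreover $h_0(\ov{\mathbb D})\subset G$. By the maximum principle for $\psi\circ h_t$, all those discs $h_t(\ov{\mathbb D})$ that lie in $G$ lie in one compact sublevel set of $\psi$. The set of such $t$ is therefore open and closed, and hence it is the whole interval.

In particular $a+te^{q(0)}v\in G$ for all these $t$ and all unit vectors $v$. Thus $d(a)\geq(1-4C_2\epsilon)e^{\RE q(0)}$, which gives \eqref{mean}.

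Next let $\tilde u$ be the convolution of $u$ with a standard nonnegative mollifier supported in $B_\eta$. Since $|\nabla u|\leq1/\eta$ on $G_\eta$, on $G_{2\eta}$ we have
$$
|\tilde u-u|\leq1,\qquad|\nabla^4\tilde u|\leq C\eta^{-4}.
$$
For $a\in G_{3\eta}$ and $|b|=\eta^3$, the inequality \eqref{mean} also holds for $\tilde u$. Expand $\tilde u$ about $a$. The terms of odd order have mean zero on the circle, and so
$$
\sum\tilde u_{\alpha\ov\beta}(a)\,b^\alpha\ov{b^\beta}\geq-C\epsilon-C\eta^{-4}|b|^4\geq-C'\eta^2|b|^2 .
$$
Hence $w=\tilde u+|z|^2$ is plurisubharmonic on $G_{3\eta}$ when $\eta_*$ is small. Put
$$
V=\{z\in G_{3\eta}\colon w(z)<-\log(3\eta)-2\}.
$$
We have $u-1\leq w\leq u+10$. On $V$ this gives $d>3e\eta$. So $V$ is a relatively compact sublevel set of $w$, and it is pseudoconvex. It also gives $G_{C_1\eta}\subset V$ for $C_1=3e^{12}$.
\end{proof}

We will use the proposition in the following form.

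\begin{cor}\label{cor}
Let $\delta>0$ be small, depending only on $n$, and put $\eta=\delta^3$. Let $J$ be a smooth structure on an open set $W\subset B_2$. Let $E$ be an open set with $E^{\delta/2}\subset W$, on which $J$ is integrable and which has a continuous $J$-plurisubharmonic exhaustion function. Let $F$ be admissible, and suppose that the matrix $\hat A$ of $F_*J$ satisfies $\|\hat A\|_{F(W),3/2}\leq\delta^{M_0}$. Put $G=F(E)$. Then $G^{\delta/4}\subset F(W)$, and there is a pseudoconvex open set $V$ with $G_{C_1\eta}\subset V\subset G$.
\end{cor}

\begin{proof}
The first inclusion holds because $F^{-1}$ is $2$-Lipschitz. Multiply $\hat A$ by a cutoff which is $1$ on $G$ and is supported in $G^{\delta/5}$. The product has $\cC^1$ norm at most $C\delta^{M_0-1}\leq\eta^8$ on $\cc^n$, and it defines the structure $F_*J$ on $G$. Apply Proposition~\ref{stab}.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec7}

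We prove here the existence of the coordinates. The example with continuous boundary is in Appendix~\ref{appA}.

\mh{Dilations}
After a real affine change of coordinates, we may assume that $p=0$ and $J(0)=J_0$. Near $0$ we have $\Omega=\{\lambda>0\}$, where $\lambda$ is a multiple of the height above a Lipschitz graph. Thus $\lambda$ is $L$-Lipschitz on $\cc^n$ for some $L\geq1$, and for some unit vector $\mathbf e$,
$$
\lambda(0)=0,\qquad\lambda(z+t\mathbf e)=\lambda(z)+t,\quad t\in\rr.
$$
The question is local, so we take $\Omega=\{\lambda>0\}$.

Replace $A(z)$ by $A(rz)$ and $\lambda(z)$ by $\lambda(rz)/r$. This does not change $L$ or $\mathbf e$, and $A$ tends to $0$ in $\cC^\infty(\ov{B_4})$ as $r\to0$. For small $r$, the structure $J$ is integrable on $\Omega\cap B_4$ and $|z|^2$ is $J$-plurisubharmonic there. Also, the neighborhood $O$ in the definition of $J$-pseudoconvexity contains $B_4$. Let $\psi$ be the exhaustion function of $\Omega\cap O$. Then for $R\leq2$, the function
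$$
\max\{\psi,(R^2-|z|^2)^{-1}\}
$$
is a $J$-plurisubharmonic exhaustion function of $\Omega\cap B_R$.

We will apply Proposition~\ref{kam} with
$$
K=\ov\Omega\cap\ov{B_1},\qquad W(\delta)=\Omega^\delta\cap B_{1+\delta},\qquad c=\frac1{4L}.
$$

\mh{Pseudoconvex neighborhoods}
We verify condition $c)$ for all $\delta\leq\delta_0$, where $\delta_0$ depends only on $n$ and $L$. Let $F$ be as in that condition, and put $\eta=\delta^3$. Corollary~\ref{cor} applies with $W=W(\delta)$ and $E=\Omega\cap B_{1+\delta/2}$. It gives $G=F(E)$ and $V$. Put
$$
C_3=C_1+1,\qquad t=4L(C_3+1)\eta,\qquad U=V-t\mathbf e .
$$
Then $U$ is pseudoconvex. For small $\delta_0$ we have $t<\delta/4$, so $U\subset G^{\delta/4}\subset F(W(\delta))$.

Let $x\in W(\eta)$. To prove $F(x)\in U_\eta$, it suffices to show that $G$ contains every $y$ with $|y-F(x)-t\mathbf e|\leq C_3\eta$. Put $x'=F^{-1}(y)$. Then $|x'-x|\leq2(t+C_3\eta)$, and so $x'\in B_{1+\delta/2}$ for small $\delta_0$. Since $F-\id$ is $c$-Lipschitz,
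$$
|x'-x-t\mathbf e|\leq C_3\eta+c|x'-x|\leq2C_3\eta+2ct.
$$
We also have $\lambda(x)\geq-L\eta$. Therefore
$$
\lambda(x')\geq-L\eta+t-L(2C_3\eta+2ct)=\frac t2-L(2C_3+1)\eta>0 .
$$
Thus $x'\in E$ and $y\in G$. This proves \eqref{nest}.

\mh{End of the proof}
Fix $\delta_0\leq\delta_*(n,c)$ as above. The tensor $\cN_J$ vanishes on the open set $\Omega\cap B_4$, so it is flat on $\ov\Omega\cap B_4$. Now take the dilation parameter $r$ so small that condition $a)$ holds and that
$$
C_l\|\cN_J\|_{\cC^l(B_3)}\leq1,\qquad l=6M_0+2.
$$
Then \eqref{flat}, with $Z=\ov\Omega$, gives both parts of condition $b)$. Proposition~\ref{kam} yields a smooth diffeomorphism $F$ near $K$ with $XF=0$ on $\Omega\cap B_1$. Since $0\in K$, these are the required coordinates. \qed

\begin{rem}\label{levi}
Suppose that $\pd\Omega$ is of class $\cC^2$ and that its Levi form for $J$ is nonnegative. Let us check that $\Omega$ is $J$-pseudoconvex at $0$. Put $\rho=-\lambda$, and let $\mathcal L$ denote the complex Hessian for $J$. On $\pd\Omega$ we have $\mathcal L\rho(v)\geq-C|v||\pd_J\rho(v)|$, with $C$ depending on $J$ and $\lambda$. The derivatives of $\rho$ are constant along lines parallel to $\mathbf e$, and $J$ is smooth. Hence in $\Omega$, near $0$,
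$$
\mathcal L\rho(v)\geq-C|v||\pd_J\rho(v)|-C|\rho||v|^2 .
$$
It follows that $\mathcal L(-\log(-\rho))(v)\geq-C'|v|^2$. For small $R$ and large $C''$, the function $-\log(-\rho)+C''|z|^2-\log(R^2-|z|^2)$ is then a plurisubharmonic exhaustion function of $\Omega\cap B_R$. At a corner one takes the maximum of several such functions.
\end{rem}

\section{The global problem. Proofs of Theorems \ref{thm2} and \ref{thm3}}\label{sec8}

\mh{Proof of Theorem \ref{thm2}}
After a translation and a dilation, we may assume that $K\subset\ov{B_1}$, and in case $b)$ that $0$ is an interior point of $K$. Take $W(\delta)=K^\delta$ and $k=6M_0+3$. Once $c$ and $\delta_0$ are fixed, \eqref{flat} shows that the first two conditions of Proposition~\ref{kam} hold if $\|J-J_0\|_{\cC^k}$ is small. It remains to verify \eqref{nest} for all sufficiently small $c$ and $\delta$, depending only on $K$.

\smallskip

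{\it Case $a)$.} Let $\ov{K^\delta}\subset O$. Let $\chi$ be a cutoff which is $0$ on $K^{\delta/4}$ and $1$ off $K^{\delta/2}$. For a small $c_1=c_1(n)$, the functions $\rho+c_1\delta^2\chi$, $\rho\in\mathcal R$, satisfy \eqref{spc} with $\Lambda+1$ and $|v|^2/2$ on the right-hand sides. If $c$ is small, their compositions with $F^{-1}$ are plurisubharmonic. Put
$$
w=c_1\delta^2\chi+\sup_{\rho\in\mathcal R}\rho,\qquad U=F\bigl(\{x\in K^\delta\colon w(x)<c_1\delta^2/2\}\bigr).
$$
The function $w\circ F^{-1}$ is continuous and plurisubharmonic on $F(K^\delta)$. Since $w>c_1\delta^2$ off $K^{\delta/2}$, the set $U$ is a relatively compact sublevel set. Hence it is pseudoconvex. On $K^{3\delta^3}$ we have $w\leq3\Lambda\delta^3<c_1\delta^2/2$ for small $\delta$. As $F^{-1}$ is $2$-Lipschitz, \eqref{nest} follows.

\smallskip

{\it Case $b)$.} We repeat the argument of section~\ref{sec7}, with a dilation in place of the translation. The Minkowski functional $\mu$ of $K$ is $L$-Lipschitz for some $L\geq1$. Let $c\leq1/(14L)$. Apply Corollary~\ref{cor} with $E=\{\mu<1\}$. With $\eta,C_3,t$ as in section~\ref{sec7}, put $U=(1-t)^{-1}V$. For small $\delta$ we have $U\subset G^{\delta/4}\subset F(K^\delta)$.

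Let $x\in K^\eta$, let $|y-(1-t)F(x)|\leq C_3\eta$, and put $x'=F^{-1}(y)$. Then $|x'-x|\leq2(3t+C_3\eta)$, and
$$
|x'-(1-t)x|\leq c|x'-x|+C_3\eta+t|F(x)-x|\leq7ct+2C_3\eta .
$$
Hence $\mu(x')\leq1-t/2+L(2C_3+1)\eta<1$. Thus $y\in G$, and \eqref{nest} follows as before. \qed

\mh{Proof of Theorem \ref{thm3}}
We first move $D$ slightly to create a concave direction. We then reglue the moved domain along a thin cylinder about a complex hyperplane.

\smallskip

{\it Moving the domain.} By Diederich--Forn\ae ss~\cite{DF}, $D$ has a smooth defining function $\rho$ such that $-(-\rho)^a$ is strictly plurisubharmonic on $D$ for some $a>0$. For small $\tau>0$, the domain $D(\tau)=\{\rho<-\tau\}$ is therefore strictly pseudoconvex. It equals $\Psi_\tau(D)$, where the diffeomorphisms $\Psi_\tau$ tend to the identity in $\cC^\infty$.

Since $D$ is not strictly pseudoconvex, we can choose a point of $\pd D(\tau)$ and a unit complex tangent vector there on which the Levi form tends to $0$ with $\tau$. In unitary coordinates centered at this point, $D(\tau)$ has a defining function $r$ with
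$$
r=-\RE z_2+O(|z|^2),\qquad r(z_1,0)=\RE(\mu z_1^2)+\kappa|z_1|^2+O(|z_1|^3).
$$
Here $\mu\in\cc$, and $\kappa>0$ tends to $0$ with $\tau$. Write $z'=(z_2,\dots,z_n)$ and $z''=(z_3,\dots,z_n)$. Put
$$
\Psi(z)=(z_1,\ z_2-\mu z_1^2-2\kappa|z_1|^2,\ z''),\qquad D'=\Psi(D(\tau)).
$$
The holomorphic term $\mu z_1^2$ does not affect $\Psi^*J_0$. Hence $(\Psi\circ\Psi_\tau)^*J_0\to J_0$ in $\cC^\infty(\ov D)$ as $\tau\to0$. By a diagonal argument, it suffices to fix $\tau$ and construct the required structures on $\ov{D'}$.

The defining function $r'=r\circ\Psi^{-1}$ satisfies $r'(z_1,0)=-\kappa|z_1|^2+O(|z_1|^3)$. So $D'$ contains the punctured disc $\{0<|z_1|\leq R,\ z'=0\}$ for small $R$. The slice $S=\{z'\colon(0,z')\in\ov{D'}\}$ is the same as that of $\ov{D(\tau)}$.

A boundary point of a bounded strictly pseudoconvex domain is a peak point for functions holomorphic near the closure; see~\cite[Chapter VI]{Ra}. So there is a function $H$, holomorphic near $\ov{D(\tau)}$, with $H(0)=0$ and $\RE H>0$ on the rest of $\ov{D(\tau)}$. By the Hopf lemma we may normalize $dH(0)=dz_2$. For $t>0$ put
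$$
h(z')=H(0,z')+t/2 .
$$
Then $h$ has no zeros on $S$, and $(z_1,h,z'')$ are holomorphic coordinates near the origin. In these coordinates $r'$ is strictly decreasing in $\RE h$. Take $R$ small, and then $t$ small. Then $D'$ contains the compact sets
$$
Y_1=\{|z_1|=R,\ |h|\leq t,\ z''=0\},\qquad Y_2=\{|z_1|\leq R,\ h=t,\ z''=0\}.
$$
Let $Y_0\subset Y_1$ be the torus on which $|h|=t$.

\smallskip

{\it Regluing.} Choose $0<b<R$ such that $h(z')$ is holomorphic and nonzero near $\ov{D'}\cap\{|z_1|\leq b\}$. Let $\chi(z_1)$ be smooth, equal to $0$ for $|z_1|\leq b/4$ and to $1$ for $|z_1|\geq b/2$. For $\epsilon>0$, wherever $h$ is defined and nonzero, put
$$
\Theta(z)=\Bigl(z_1\exp\frac{\epsilon\chi(z_1)}{z_1h(z')},\ z'\Bigr).
$$
For small $\epsilon$, define $J_\epsilon=\Theta^*J_0$ for $|z_1|<b$ and $J_\epsilon=J_0$ for $|z_1|>b/2$. The definitions agree on the overlap, where $\Theta$ is holomorphic. Thus $J_\epsilon$ is a complex structure near $\ov{D'}$. It tends to $J_0$ in $\cC^\infty$ as $\epsilon\to0$, and $z_2,\dots,z_n$ are $J_\epsilon$-holomorphic.

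\smallskip

{\it Holomorphic functions.} Let $f$ be $J_\epsilon$-holomorphic on $D'$. Near $Y_1$ it is holomorphic in the usual sense. Near $Y_0\cup Y_2$ the map $\Theta$ is $J_\epsilon$-holomorphic and close to the identity. So for small $\epsilon$, the function $g=f\circ\Theta^{-1}$ is holomorphic on a neighborhood of $Y_0\cup Y_2$ that does not depend on $\epsilon$ or $f$.

Fix a small $z''$, and expand in Laurent series near the torus:
$$
f=\sum a_{kl}z_1^kh^l,\qquad g=\sum b_{kl}z_1^kh^l .
$$
Since $f$ is holomorphic near $Y_1$, we have $a_{kl}=0$ for $l<0$. For $k<0$, the coefficient of $z_1^k$ in $g$ is holomorphic on an annulus about $|h|=t$. It vanishes near $h=t$, because $g$ is holomorphic near $Y_2$. Hence $b_{kl}=0$ for $k<0$.

Put $\xi=z_1h$. On the torus, $\Theta(z_1,h)=(z_1e^{\epsilon/\xi},h)$. This map commutes with the rotations $(z_1,h)\mapsto(e^{i\theta}z_1,e^{-i\theta}h)$. Comparing the $m$-th Fourier components in $f=g\circ\Theta$, we get
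$$
\xi^m\alpha_m(\xi)=\beta_m(\xi e^{\epsilon/\xi}),\qquad|\xi|=Rt,
$$
where
$$
\alpha_m(\xi)=\sum_{l\geq0}a_{l+m,l}\,\xi^l,\qquad\beta_m(\xi)=\sum_{k\geq0}b_{k,k-m}\,\xi^k .
$$
Both series converge on a fixed disc of radius greater than $Rt$.

On the segment $-Rt\leq\xi<0$ we have $|\xi e^{\epsilon/\xi}|\leq Rt$. So the identity continues analytically along this segment. As $\xi\to0$ there, the right side tends to $\beta_m(0)$ faster than any power of $\xi$. The left side is meromorphic at $0$, and therefore it is constant. This means that $a_{kl}=0$ unless $k=0$.

Thus $\pd f/\pd z_1=0$ near $Y_0$. The $J_\epsilon$-holomorphic $n$-form $df\wedge dz_2\wedge\dots\wedge dz_n$ vanishes on an open set, and hence on all of $D'$. So at every point the differentials of all $J_\epsilon$-holomorphic functions on $D'$ lie in the span of $dz_2,\dots,dz_n$. \qed

\appendix

\section{A counterexample with continuous boundary}\label{appA}

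We prove the last assertion of Theorem~\ref{thm1} for $n=3$, with coordinates $(z,w,\zeta)$. For larger $n$ the same argument applies to the product with $\cc^{n-3}$.

\mh{The domain}
For $j\geq1$ put $b_j=4^{-j}$ and
$$
\Delta_j=\{|z-b_j|<b_j/10\},\qquad\Delta_j'=\{|z-b_j|<b_j/20\}.
$$
The discs $|z-b_j|\leq b_j/5$ are pairwise disjoint. Let $N_j$ be positive integers, to be chosen later, and put
$$
\ell_j(z)=\log\bigl|1-\bigl(10(z-b_j)/b_j\bigr)^{N_j}\bigr|,\qquad\phi_j=\max\{-b_j,\ \kappa_j(\ell_j-\ell_j(0))\}.
$$
Each $\phi_j$ is continuous and subharmonic. Given $N_j$, choose $\kappa_j>0$ so small that $\phi_j\leq2^{-j}|z|/20$ on the unit disc, and that $|\phi_j|$ has the same bound there off the annulus $b_j/20<|z-b_j|<b_j/5$.

The series $\phi=\sum\phi_j$ converges uniformly on the unit disc, and $\phi(0)=0$. Moreover,
$$
\phi\leq b_j/16\ \text{ on }\ov{\Delta_j},\qquad\phi\geq-b_j/16\ \text{ on }\Delta_j',
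$$
while $\phi\leq-15b_j/16$ at $N_j$ equally spaced points of $\pd\Delta_j$. The domain
$$
\Omega_0=\{(z,w)\colon|z|<1,\ \IM w>\phi(z)\}
$$
is pseudoconvex. Near $0$, the boundary of $\Omega=\Omega_0\times\cc$ is a continuous graph.

\mh{The structure}
Put $w_j=-ib_j/4$. Let $g_j\in\cC^\infty(\cc)$ equal $1/(w-w_j)$ for $|w-w_j|\geq b_j/8$. Let $\chi_j\in\cC_0^\infty(\Delta_j')$ have integral $1$. Choose $c_j>0$ so small that
$$
f(z,w)=\sum c_j\chi_j(z)g_j(w)
$$
converges in $\cC^\infty$. These choices do not involve the $N_j$. The lower bound for $\phi$ on $\Delta_j'$ shows that $f_{\ov w}=0$ on $\Omega_0$.

Let $J$ be the structure whose $(0,1)$ vectors are spanned by $\pd_{\ov z}+f\pd_\zeta$, $\pd_{\ov w}$ and $\pd_{\ov\zeta}$. Since $\Omega_0$ is pseudoconvex, $\db v=f\,d\ov z$ has a solution $v\in\cC^\infty(\Omega_0)$. The map $(z,w,\zeta-v)$ identifies $(\Omega,J)$ with $(\Omega,J_0)$. So $J$ is integrable on $\Omega$, and $\Omega$ is $J$-pseudoconvex.

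\mh{Nonexistence of coordinates}
Suppose that smooth coordinates as in Theorem~\ref{thm1} exist near $0$. One of them, say $G$, has $G_\zeta(0)\neq0=G_{\ov\zeta}(0)$. Its level set through $0$ is a smooth graph $\zeta=u(z,w)$. Differentiating $G(z,w,u)=G(0)$, we find that $u_{\ov z}=f$ and $u_{\ov w}=0$ on $\Omega_0$, near $0$. For large $j$ define
$$
I_j(w)=\frac1{2i}\int_{\pd\Delta_j}u(z,w)\,dz,\qquad|w|<b_j/2 .
$$
For these $w$, the function $u_{\ov w}(\cdot,w)$ vanishes at $N_j$ equally spaced points of $\pd\Delta_j$. If also $\IM w>b_j/4$, then $\ov{\Delta_j}\times\{w\}\subset\Omega_0$ and Stokes' theorem applies. Since $u$ is of class $\cC^2$ near $0$, for all large $j$ we obtain
\begin{equation}\label{Ij}
\|I_j\|_{\cC^1}\leq1,\qquad|\pd_{\ov w}I_j|\leq\frac1{N_j},\qquad I_j(w)=\frac{c_j}{w-w_j}\ \text{ for }\IM w>\frac{b_j}4 .
\end{equation}

Now fix $j$. If $N_j$ is large enough, no function on the disc $|w|<b_j/2$ satisfies \eqref{Ij}. Otherwise the Arzel\`a--Ascoli theorem would give a holomorphic function on this disc which agrees with $c_j/(w-w_j)$ on an open subset. This is impossible, since $w_j$ lies in the disc. Choosing every $N_j$ in this way, we reach a contradiction. \qed

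\end{document}
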